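\documentclass[12pt]{article}
\title{Non-henselian NIP rings in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{GL}{Geometric Lang conjecture (GL)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
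\newcommand{\bL}{\mathbf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}
\maketitle

\begin{abstract}
Johnson proved that NIP $\Ff_p$-algebras are finite products of henselian local rings, and conjectured the same for all NIP rings. Assume the geometric Lang conjecture, a proof of which has recently been announced. We show that Johnson's conjecture is then false, as is the henselianity conjecture for NIP valued fields, in every residue characteristic. There is a non-henselian NIP discrete valuation ring with completion $\Zz_p$, and there are NIP principal ideal domains with any finite positive number of maximal ideals. In the other direction, and unconditionally, we extend Johnson's theorem to all $n$-dependent rings of positive characteristic.
\end{abstract}

\section{Introduction}

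Two conjectures predict that Hensel's lemma follows from the model-theoretic condition NIP (for which see \cite{Simon}):
\begin{itemize}
\item The \emph{henselianity conjecture}: all NIP valued fields are henselian.
\item The \emph{generalized henselianity conjecture} \cite[Conjecture~1.2]{Noeth}: all NIP rings are finite products of henselian local rings.
\end{itemize}
Johnson proved the first in positive characteristic \cite[Theorem~2.8]{IA}, the second for $\Ff_p$-algebras \cite[Theorem~3.21]{Fp}, and both in finite dp-rank \cite{VI, Noeth}. His theorem on valued fields of positive characteristic was extended to $n$-dependent theories by Chernikov and Hempel \cite{CH}, and to existential fragments by Soto Moreno \cite{Soto}. Halevi, Hasson, and Jahnke \cite{HHJ} deduced the henselianity conjecture from Shelah's conjecture that an infinite NIP field is separably closed, real closed, or henselian for some non-trivial valuation.

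Very recently, Conant, Freitag, Terry, Tran, Walsberg, and Ye \cite{New} constructed a stable field of characteristic $0$ that is not algebraically closed. Their result is conditional on the following statement.

\begin{GL}
Every smooth projective complex variety $X$ of general type has a dense Zariski open subset $U$ such that all integral closed subvarieties of $X$ that meet $U$ are of general type.
\end{GL}

OpenAI has announced a proof of GL; see \cite[Theorem~3.4]{New} and the reference given there. We have not verified that proof, and we keep GL as an explicit hypothesis.

The field of \cite{New} contradicts Shelah's conjecture. It does not decide either henselianity conjecture, because a stable field defines no non-trivial valuation. Here we show that GL refutes both. So the restriction on the characteristic in Johnson's theorem is necessary, even for discrete valuation rings with finite residue field. The assumption of NIP, on the other hand, can be weakened.

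\subsection{Main results}
Rings are commutative with $1$. The results of Section~\ref{sec:p} are unconditional. Let $R$ be a ring of positive characteristic that is $n$-dependent for some $n$.
\begin{itemize}
\item The primes of $R$ above any given prime form a chain (Proposition~\ref{chain}).
\item $R$ is a finite product of henselian local rings (Theorem~\ref{positive}).
\end{itemize}
In Sections~\ref{sec:adm} and~\ref{sec:zero} we turn to characteristic $0$. \emph{Assuming GL}, we prove the following for every $n\ge1$.
\begin{itemize}
\item Let $(L,v)$ be any NIP henselian non-trivially valued field of characteristic $0$. There is an NIP structure $(K,v_1,\ldots,v_n)$ in which the $v_j$ are pairwise independent non-henselian valuations, each with henselization elementarily equivalent to $(L,v)$ (Theorem~\ref{valued}).
\item There is a non-henselian NIP discrete valuation ring with completion $\Zz_p$, and an NIP principal ideal domain with exactly $n$ maximal ideals (Corollary~\ref{rings}).
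\item Some subfield of $\Rr$ is NIP and unstable, is not real closed, and has no non-trivial henselian valuation (Corollary~\ref{ordered}).
\end{itemize}

Admissible extensions, and the idea of building a field by adjoining generic points of all admissible varieties, are due to \cite{New}. We run that construction together with $n$ generic embeddings into a topological field $L$. The main work is to show that the structure pulled back from $L$ is NIP. From \cite{New} we use only geometric lemmas, quoted below, and not the stability theorem. The auxiliary results of Section~\ref{sec:finite} concern pure fields, and we claim no priority over \cite{New} for them. Deriving uniformity from Lang's conjectures by fibered powers goes back to \cite{CHM, AV}, and our handling of the constant field follows the theory of dense pairs \cite{vdD}.

\section{Rings of positive characteristic} \label{sec:p}

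Write $[m]=\{0,\ldots,m-1\}$. A formula $\phi(u;y_1,\ldots,y_n)$ has IP$_n$ if for every $m$ there are tuples $b_{l,i}$ ($1\le l\le n$, $i\in[m]$) and $a_S$ ($S\subseteq[m]^n$) such that
\[
\phi(a_S;b_{1,\eta_1},\ldots,b_{n,\eta_n})\iff\eta\in S .
\]
A structure is \emph{$n$-dependent} if no formula has IP$_n$. This property passes to interpretable structures. It is NIP when $n=1$, and it becomes weaker as $n$ grows.

\subsection{An Artin-Schreier configuration}
The first lemma parametrizes the group used by Kaplan, Scanlon, and Wagner \cite{KSW}. Doing this with Moore matrices is an idea from Bays's appendix to \cite{CH}.

\begin{lemma} \label{moore}
Let $E$ be a perfect field of characteristic $p$, and let $\beta_1,\ldots,\beta_N\in E$ be $\Ff_p$-linearly independent. There are $h,g_1,\ldots,g_N\in E[T]$ such that $g_i^p-g_i=\beta_ih$ for all $i$, and the image of $g=(g_1,\ldots,g_N):E\to E^N$ contains $\Ff_p^N$.
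\end{lemma}
\begin{proof}
Powers of vectors are taken coordinatewise. By Moore's determinant formula, if the entries of $\gamma\in E^N$ are $\Ff_p$-independent, then any $N$ consecutive vectors $\gamma^{p^j}$ form a basis of $E^N$. Choose $\alpha\ne0$ such that $\alpha^\perp$ is spanned by the $\beta^{p^{-j}}$ with $1\le j<N$.

The entries of $\alpha$ are $\Ff_p$-independent. Otherwise some non-zero $e\in\Ff_p^N$ equals $\sum_{j=1}^rc_j\beta^{p^{-j}}$ with $r<N$ and $c_r\ne0$. Taking $p$th roots gives a second expression for $e$, involving $\beta^{p^{-r-1}}$. This contradicts the independence of $\beta^{p^{-1}},\ldots,\beta^{p^{-N}}$.

We can therefore define $g\in E[T]^N$ by the linear equations
\[
\alpha^{p^j}\cdot g=T^{p^j}\qquad(0\le j<N).
\]
Comparing each equation with the $p$th power of the previous one gives $\alpha^{p^j}\cdot(g^p-g)=0$ for $1\le j<N$. The vector $\beta$ solves the same $N-1$ independent equations, so $g^p-g=h\beta$ for some $h\in E[T]$. Finally, $g(\alpha\cdot e)=e$ for $e\in\Ff_p^N$.
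\end{proof}

\begin{lemma} \label{config}
Fix $m$ and $n$. There are non-zero $y_{l,i}\in\Ff_p[X]$, polynomials $u_S\in\Ff_p[X]$, and functions $z_{S,\eta}\in\Ff_p(X)$ regular at $0$ and $1$, such that for all $S\subseteq[m]^n$ and $\eta\in[m]^n$,
\[
u_S=y_{1,\eta_1}\cdots y_{n,\eta_n}(z_{S,\eta}^p-z_{S,\eta}),\qquad z_{S,\eta}(0)=0,\qquad z_{S,\eta}(1)=0\iff\eta\in S.
\]
\end{lemma}
\begin{proof}
Let $E$ be the perfect closure of $\Ff_p(X)$, and let $v_0,v_1$ be its valuations at $X=0$ and $X=1$. Start with $y_{l,i}=X^{im^{l-1}}$. The elements $\beta_\eta=(y_{1,\eta_1}\cdots y_{n,\eta_n})^{-1}$ are distinct powers of $X$, so Lemma~\ref{moore} gives $h$ and $g=(g_\eta)$. Given $S$, choose $t_0,t_1\in E$ such that $g(t_0)=0$ and $g(t_1)$ is the indicator function of the complement of $S$. By weak approximation, choose $t\in E$ so close to each $t_j$ that $v_j(g_\eta(t)-g_\eta(t_j))>0$ for all $\eta$ and $j=0,1$. Put $u_S=h(t)$ and $z_{S,\eta}=g_\eta(t)$.

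The required equations and residues now hold in $E$. A power of Frobenius moves all the data into $\Ff_p(X)$. Finally, multiply all the $u_S$ and all the $y_{1,i}$ by a common denominator of the $u_S$.
\end{proof}

\subsection{Henselianity}
As in \cite{IA, Fp}, we compare the residues of an Artin-Schreier root at two primes.

\begin{proposition} \label{chain}
Let $R$ be an $n$-dependent ring of positive characteristic, and let $\qq$ be a prime ideal. The primes containing $\qq$ form a chain.
\end{proposition}
\begin{proof}
The ideal $\qq$ contains a prime number $p$. Passing to $R/pR$, we may assume that $R$ is an $\Ff_p$-algebra. Suppose $\pp_0,\pp_1\supseteq\qq$ are incomparable primes. Take $a_0\in\pp_0\setminus\pp_1$ and $a_1\in\pp_1\setminus\pp_0$. Put $e=a_0+a_1$, $s=a_0a_1$, and $x=a_0/e\in R[1/e]$. We show that the following formula $\phi(u,c;y_1,\ldots,y_n)$ has IP$_n$:
\begin{equation} \label{eq:as}
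\exists w,w':\ u(c+sw')^p=y_1\cdots y_n\big((sw)^p-sw(c+sw')^{p-1}\big).
\end{equation}

Fix $m$ and take the data of Lemma~\ref{config}. If $\eta\in S$, write $z_{S,\eta}=f/g$ with $f(0)=f(1)=0$ and $g(0)=g(1)=1$. (Replace the reduced denominator by its $(p-1)$st power.) Since $x^2-x=-s/e^2$, both $f(x)$ and $g(x)-1$ are multiples of $s$ in $R[1/e]$. So $\phi(u_S(x),1;y_{1,\eta_1}(x),\ldots,y_{n,\eta_n}(x))$ holds in $R[1/e]$.

The equation in (\ref{eq:as}) is homogeneous of degree $p$ in $(c,w,w')$. It is also preserved when each $y_l$ is multiplied by $e^r$ and $u$ by $e^{nr}$. So we can clear denominators in these finitely many instances. We obtain an integer $r$, elements $\hat u_S,\hat y_{l,i}\in R$ mapping to $e^{nr}u_S(x)$ and $e^ry_{l,i}(x)$, and a high power $c$ of $e$, such that
\begin{equation} \label{eq:inst}
R\models\phi(\hat u_S,c;\hat y_{1,\eta_1},\ldots,\hat y_{n,\eta_n})
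\end{equation}
whenever $\eta\in S$.

Conversely, suppose (\ref{eq:inst}) holds, with witnesses $w,w'$. Let $D_j\subseteq\Frac(R/\qq)$ be the localization of $R/\qq$ at $\pp_j$. The image of $x$ has residue $j$ in $D_j$, for $j=0,1$. It is thus neither zero nor a root of unity, so it is transcendental over $\Ff_p$, and we identify it with $X$. Then $z=z_{S,\eta}$ lies in $D_j$ with residue $z(j)$, while $z'=sw/(c+sw')$ lies in $D_j$ with residue $0$. By (\ref{eq:as}), $z^p-z=z'^p-z'$, so $z-z'\in\Ff_p$. Hence $z(1)=z(0)=0$, and $\eta\in S$.
\end{proof}

The next lemma adapts an observation of Simon for NIP rings; see \cite[Fact~2.1]{Fp}.

\begin{lemma} \label{semilocal}
An $n$-dependent ring has finitely many maximal ideals.
\end{lemma}
\begin{proof}
Suppose we have distinct maximal ideals $\mm_\eta$ for $\eta\in[m]^n$. Choose $b_{l,i}$ congruent to $0$ modulo $\mm_\eta$ if $\eta_l=i$, and to $1$ otherwise. Let $I_\eta=(b_{1,\eta_1},\ldots,b_{n,\eta_n})\subseteq\mm_\eta$. The element $e_\eta=1-\prod_l(1-b_{l,\eta_l})$ lies in $I_\eta$, and is $1$ modulo $\mm_\nu$ for $\nu\ne\eta$. So $\prod_{\nu\in S}e_\nu\in I_\eta$ exactly when $\eta\in S$. If $m$ can be arbitrarily large, the formula $u\in(y_1,\ldots,y_n)$ has IP$_n$.
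\end{proof}

\begin{theorem} \label{positive}
Every $n$-dependent ring $R$ of positive characteristic is a finite product of henselian local rings.
\end{theorem}
\begin{proof}
Let $\mm_1,\ldots,\mm_r$ be the maximal ideals. For $i\ne j$, no prime lies in $\mm_i\cap\mm_j$, by Proposition~\ref{chain}. So the multiplicative set $(R\setminus\mm_i)(R\setminus\mm_j)$ contains $0$. Taking products, we find $s_i\notin\mm_i$ with $s_is_j=0$ for all $i\ne j$. Then $s_i\in\mm_j$ for $j\ne i$, so $s=\sum s_i$ is a unit. The elements $s_i/s$ are orthogonal idempotents, and they split $R$ into $r$ local rings.

Let $R'$ be one of the factors and let $f\in R'[T]$ be monic. The ring $R'[T]/(f)$ is interpretable in $R$, so it too is a product of local rings. This property characterizes henselian local rings \cite[Chapter~I]{Raynaud}.
\end{proof}

\section{Admissible extensions} \label{sec:adm}

From now on, fields have characteristic $0$, and tuples are finite unless we say otherwise.

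\subsection{Varieties of general type}
An integral variety over an algebraically closed field is \emph{of general type} if a smooth projective model has big canonical bundle. Points count as varieties of general type.

\begin{definition}
A tuple $a$ is \emph{of general type over} a field $F$ if its locus over $F^{\alg}$ is of general type. An extension $M/F$ is \emph{admissible}, written $F\le M$, if every tuple in $M$ of general type over $F$ lies in $F$. An $F$-variety $V$ is \emph{admissible} if it is geometrically integral and $F\le F(V)$.
\end{definition}

By \cite[Lemma~4.4]{New}, a geometrically integral variety is admissible exactly when, over $F^{\alg}$, it dominates no positive-dimensional variety of general type. For example, affine spaces and smooth conics are admissible.

Admissible extensions are regular. If $F\le M$ and $F\subseteq M'\subseteq M$, then $F\le M'$. If $a$ is of general type over $\Qq(Y)$, then it is of general type over $\Qq(c)$ for some tuple $c$ from $Y$. The following facts do not depend on GL.

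\begin{fact}[{\cite[Lemmas 4.3, 4.5, Corollaries 3.2, 4.6]{New}}] \label{basic}
~
\begin{enumerate}
\item \label{ext} If $a$ and $b$ are of general type over $F$, then $ab$ is of general type over every field $F'\supseteq F$.
\item \label{tower} If $b$ is of general type over $F$, and $a$ is of general type over $F(b)$, then $ab$ is of general type over $F$.
\item \label{trans} The relation $\le$ is transitive. A directed union of admissible extensions of $F$ is admissible over $F$.
\item \label{base} If $M$ and $F'$ are linearly disjoint over $F$, then $F\le M$ if and only if $F'\le MF'$.
\item \label{constr} In an algebraic family of affine schemes defined over $\Qq$, the parameters with admissible fiber form a constructible set defined over $\Qq$.
\end{enumerate}
\end{fact}

The curve $y^2=x^5+1$ has genus $2$, so each of its points is of general type over $\Qq$. Given a tuple $c$, let $c^+$ consist of $c$ and a square root of $c_l^5+1$ for each coordinate $c_l$. Then $c^+$ is algebraic over $\Qq(c)$, and of general type over $\Qq$ by Fact~\ref{basic}(\ref{ext}).

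We also need Abramovich's fibered power theorem.

\begin{fact}[{\cite[Theorem~0.1]{Abr}}] \label{fibered}
Let $E/\Cc$ be finitely generated, and let $V$ be a geometrically integral $E$-variety of general type and positive dimension. There is $d$ such that for all large $N$, the field $E(V^N)$ contains a tuple $w$ of general type over $\Cc$ with $[E(V^N):E(w)]\le d$.
\end{fact}

In geometric terms, take a smooth projective family $X\to B$ with generic fiber birational to $V$. The theorem says that for large $N$, the image $W_N$ of the $N$-pointed birational moduli map on $X^N_B$ is of general type. This map identifies general points of a fiber $X_b^N$ only when they differ by a birational automorphism of $X_b$. So we may take $w$ to generate $\Cc(W_N)$, and $d$ to be the order of the finite group $\operatorname{Bir}(V_{E^{\alg}})$.

\subsection{A finiteness theorem} \label{sec:finite}
\textbf{For the rest of the paper we assume GL.} It enters only through the next lemma.

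A \emph{Lang formula} is a quantifier-free ring formula $\phi(z;y)$ without parameters such that, whenever $\phi(a;c)$ holds in a field, $a$ is of general type over $\Qq(c)$.

\begin{lemma} \label{lang}
If $a$ is of general type over $\Qq(c)$, then $\phi(a;c)$ holds for some Lang formula $\phi$.
\end{lemma}
\begin{proof}
By Fact~\ref{basic}(\ref{tower}), $ac^+$ is of general type over $\Qq$. By GL, in the form of \cite[Corollary~3.6]{New}, it lies in a constructible set $Z$ over $\Qq^{\alg}$ all of whose points, in any field, are of general type over $\Qq$. Adding the Galois conjugates of $Z$, we may assume that $Z$ is defined over $\Qq$. Let $\phi(z;y)$ be a quantifier-free formula which says, in algebraically closed fields, that $zy^+\in Z$ for some choice of $y^+$. If $\phi(a';c')$ holds, then some $a'c'^+$ is of general type over $\Qq$, and hence over $\Qq(c')^{\alg}$. This means that $a'$ is of general type over $\Qq(c')$.
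\end{proof}

Thus $F\le M$ if and only if, for all Lang formulas $\phi$ and tuples $c$ in $F$, the solutions of $\phi(z;c)$ in $M$ lie in $F$. In particular, admissible pairs $(M,F)$ form an elementary class, which is \cite[Proposition~5.2]{New}.

For a Lang formula $\phi(z;x,y)$, let $\sigma_\phi(b,s)$ be the following first-order statement about tuples $b,s$ in a pair of fields $(M,F)$:
\begin{quote}
The tuple $s$ is linearly independent over $F$. Whenever $\phi(z;b,c)$ holds with $z$ in $M$ and $c$ in $F$, each coordinate $z_l$ is a quotient of two $F$-linear combinations of $s$.
\end{quote}
Since $s$ is independent, the condition on $z_l$ says that the tuple $(s,z_ls)$ is linearly dependent over $F$.

\begin{proposition} \label{finite}
Let $F\le M$, let $\phi(z;x,y)$ be a Lang formula, and let $b$ be a tuple in $M$. Then $(M,F)\models\sigma_\phi(b,s)$ for some tuple $s$ in $M$.
\end{proposition}
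\begin{proof}
We first reduce to the case where $F$ is algebraically closed. By regularity and Fact~\ref{basic}(\ref{base}), $F^{\alg}\le MF^{\alg}=M\otimes_FF^{\alg}$. Suppose $s'$ works for this pair. Choose an $F$-independent tuple $s$ in $M$ whose $F^{\alg}$-span contains $s'$. Then $s$ works for $(M,F)$, by linear disjointness.

Now let $F=F^{\alg}$, and suppose that no $s$ works. These assumptions and $F\le M$ persist in elementary extensions of the pair, so we may assume $\Cc\subseteq F$. By compactness, in a further elementary extension there are tuples $x_i=(z_i,c_i^+)$ for $i<\omega+\omega$ such that
\begin{equation} \label{eq:new}
c_i^+\text{ lies in }F,\qquad\phi(z_i;b,c_i)\text{ holds},\qquad z_i\text{ does not lie in }F(b,z_{<i}).
\end{equation}
Indeed, if $z_i$ could not be chosen, then a basis of the $F$-span of finitely many monomials in $b,z_{<i}$ would serve as $s$. The conditions (\ref{eq:new}) are type-definable, so by Ramsey's theorem we may take the sequence to be indiscernible over $\Cc(b)$. Each $x_i$ is of general type over $\Qq(b)$, by Fact~\ref{basic}(\ref{ext}) and (\ref{tower}).

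Consider the average type of $(x_i)_{i<\omega}$ in the theory of algebraically closed fields. It is definable over $x_{<\omega}$, so it is the generic type of a geometrically integral variety $V$ over $E=\Cc(x_0,\ldots,x_m)$ for some $m$. For each $j$, indiscernibility makes $x_{\omega+j}$ a generic point of $V$ over $\Cc(b,x_{<\omega+j})$. So $V$ is of general type by Fact~\ref{basic}(\ref{ext}), and $\dim V>0$ because these points are distinct. Moreover,
\[
E(V^N)\cong E(x_\omega,\ldots,x_{\omega+N-1})\subseteq M .
\]
For large $N$, take $d$ and $w$ from Fact~\ref{fibered}. The tuple $w$ is of general type over $F$, so it lies in $F$. The field $F'=F(b,z_{<\omega})$ therefore contains $E(w)$, and
\[
[F'(z_\omega,\ldots,z_{\omega+N-1}):F']\le d .
\]
By (\ref{eq:new}) this degree is at least $2^N$, which is absurd for large $N$.
\end{proof}

\begin{corollary} \label{hull}
If $F\le M$ and $Y_0\subseteq M$ is countable, then $F(Y)\le M$ for some countable $Y$ with $Y_0\subseteq Y\subseteq M$.
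\end{corollary}
\begin{proof}
Obtain $Y_{i+1}$ from $Y_i$ by adding a tuple $s$ with $\sigma_\phi(b,s)$, for each Lang formula $\phi$ and each tuple $b$ from $Y_i$. By Lemma~\ref{lang}, $Y=\bigcup_iY_i$ works.
\end{proof}

\begin{corollary} \label{ultra}
Let $F=\prod_\cU F_i$ be an ultraproduct of subfields of a field $\Omega$. Let $V\subseteq\Aa^r$ be a geometrically integral closed subvariety over $F$. Define $V_i$ over $F_i$ by choosing representatives for generators of the ideal of $V$, so that almost all $V_i$ are geometrically integral. Let $a_i$ be a generic point of $V_i$ over $F_i$, and let $a$ be the class of $(a_i)$. Then $a$ is generic on $V$ over $F$, and
\[
F(a)\le\textstyle\prod_\cU F_i(a_i).
\]
\end{corollary}
\begin{proof}
Choose a coordinate projection that is dominant and generically finite on $V$. For almost all $i$ it is dominant on $V_i$, of the same degree. Let $t_i$ and $t$ be the images of $a_i$ and $a$. Then $t_i$ is algebraically independent over $F_i$. So $t$ is algebraically independent over $F$, and $a$ is generic. Put $M=\prod_\cU F_i(t_i)$. The degrees $[F_i(a_i):F_i(t_i)]$ are bounded, so $\prod_\cU F_i(a_i)=M(a)$.

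Let $T$ be a tuple of indeterminates of the same length as $t$, and let $\phi(z;x,y)$ be a Lang formula. Apply Proposition~\ref{finite} to $\Omega\le\Omega(T)$. It bounds the degrees of the rational functions that solve $\phi(z;T,c)$, uniformly for $c$ in $\Omega$. The same bound holds in each $F_i(T)$. So for $c$ in $F$, every solution of $\phi(z;t,c)$ in $M$ lies in $F(t)$. By Lemma~\ref{lang}, $F(t)\le M$. The regular extension $M/F(t)$ is linearly disjoint from the algebraic extension $F(a)/F(t)$, and Fact~\ref{basic}(\ref{base}) gives $F(a)\le M(a)$.
\end{proof}

\section{NIP rings of characteristic zero} \label{sec:zero}

\subsection{Generic embeddings}
Let $L$ be either a real closed ordered field, or a henselian non-trivially valued field of characteristic $0$, with no further structure. A \emph{box} is a product of open intervals or of open balls.

\begin{fact} \label{top}
~
\begin{enumerate}
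\item \label{ift} Let $a$ be a smooth $L$-point of a $d$-dimensional variety $V\subseteq\Aa^r$. Some coordinate projection sends each neighborhood of $a$ in $V(L)$ to a set with non-empty interior in $L^d$.
\item \label{interior} Let $a$ be a tuple in $L$, with locus $V$ over a subfield $F$. A formula over $F$ that holds at $a$ holds on a neighborhood of $a$ in $V(L)$.
\item \label{dense} In the valued case, a dense henselian subfield of $L$ is an elementary substructure.
\end{enumerate}
\end{fact}

Part (\ref{ift}) is the implicit function theorem \cite{PZ}. Parts (\ref{interior}) and (\ref{dense}) follow from quantifier elimination, which in the valued case is relative to the leading term sorts $\mathrm{RV}_m$ \cite{Basarab, Flenner}. Indeed, the truth of a formula over $F$ depends on the signs or leading terms of finitely many polynomials over $F$. Those that vanish at $a$ vanish on $V$, and the others have constant sign or leading term near $a$. For (\ref{dense}), a dense subfield has the same leading term sorts as $L$.

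Until Section~\ref{sec:failure}, assume also that $L$ is uncountable and has a countable dense subfield $k$. We may take $k$ relatively algebraically closed in $L$. Every non-empty open subset of $L$ is uncountable, since its $k$-translates cover $L$. Fix $n\ge1$.

\begin{lemma} \label{construct}
There are countable fields $k=K_0\subseteq K_1\subseteq\cdots$ with union $K$, and $k$-embeddings $\iota_1,\ldots,\iota_n:K\to L$, with the following properties.
\begin{enumerate}
\item $k\le K$.
\item \label{disjoint} The map $\iota_1\otimes\cdots\otimes\iota_n:K\otimes_k\cdots\otimes_kK\to L$ is injective.
\item \label{points} Let $V\subseteq\Aa^r$ be an admissible closed subvariety over $K_m$. For each $j$, let $U_j\subseteq L^r$ be a box containing a smooth point of $\iota_j(V)$. Then there is $a\in V(K)$, generic over $K_m$, such that $K_m(a)\le K$ and $\iota_j(a)\in U_j$ for all $j$.
\end{enumerate}
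\end{lemma}
\begin{proof}
Suppose $K_m$ and the embeddings on it are given. Consider the data $\tau=(V,U_1,\ldots,U_n)$ as in (\ref{points}), with boxes taken from a fixed countable basis. There are countably many. Obtain $K_{m+1}$ by adjoining to $K_m$ independent generic points $a_\tau$ of the corresponding varieties. Adjoining them one at a time, in any order, gives admissible extensions by Fact~\ref{basic}(\ref{base}). So $K_m\le K_m(a_\tau)\le K_{m+1}$ for each $\tau$.

List the pairs $(\tau,j)$ in order type $\omega$. Successively choose $\iota_j(a_\tau)$ in $U_j\cap\iota_j(V)(L)$, generic on $\iota_j(V)$ over the countable field generated by $\iota_1(K_m),\ldots,\iota_n(K_m)$ and all earlier choices. This is possible by Fact~\ref{top}(\ref{ift}), because non-empty open sets are uncountable. These choices extend each $\iota_j$ to $K_{m+1}$.

Now (1) and (\ref{points}) follow from Fact~\ref{basic}(\ref{trans}). The fields $\iota_j(K)$ are algebraically independent over $k$ by construction, and they are regular over $k$. This gives (\ref{disjoint}).
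\end{proof}

Write $\iota a=(\iota_1a,\ldots,\iota_na)$. Let $\cL$ be the language of rings together with a predicate for $k$ and, for each parameter-free formula $\theta$ in the language of $L$, a relation $R_\theta$. We make $K$ an $\cL$-structure by
\[
K\models R_\theta(a)\iff L\models\theta(\iota a).
\]
We will show that this structure is NIP whenever $L$ is.

Consider the many-sorted structure consisting of $K$, $k$, $L$, the maps $\iota_j$, the family $(K_m)_{m<\omega}$ with its index sort, and Skolem functions for the pair $(K,k)$. Fix an $\aleph_2$-saturated ultrapower of it \cite[Section~6.1]{CK}, with ultrafilter $\cU$. Let $\bK,\bk,\bL$ be the ultrapowers of $K,k,L$. Then $\bk\le\bK$, the field $\bk$ is dense and relatively algebraically closed in $\bL$, and Lemma~\ref{construct}(\ref{disjoint}) holds for $\bK$ over $\bk$. Each of these assertions is a scheme of first-order sentences.

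\begin{lemma} \label{rich}
Let $A\subseteq\bK$ be a countable field with $A\bk\le\bK$. Let $V\subseteq\Aa^r$ be an admissible closed subvariety over $A$. For each $j$, let $U_j\subseteq\bL^r$ be a box containing a smooth point of $\iota_j(V)$. Then there is $a\in V(\bK)$, generic over $A\bk$, such that $A\bk(a)\le\bK$ and $\iota_j(a)\in U_j$ for all $j$.
\end{lemma}
\begin{proof}
By saturation, $A$ lies in a field $F=\prod_\cU K_{m(i)}$, and $F$ also contains $\bk$. Represent $V$ and $U_j$ by varieties $V_i$ over $K_{m(i)}$ and boxes $U_{j,i}$. By Fact~\ref{basic}(\ref{constr}) and the Jacobian criterion, Lemma~\ref{construct}(\ref{points}) applies for almost all $i$. It gives points $a_i$, whose class $a$ satisfies $\iota_j(a)\in U_j$. By Corollary~\ref{ultra}, $a$ is generic over $F$. Finally,
\[
A\bk(a)\le F(a)\le\textstyle\prod_\cU K_{m(i)}(a_i)\le\bK .
\]
The first relation follows from $A\bk\le F$ by Fact~\ref{basic}(\ref{base}). The second is Corollary~\ref{ultra}. The third holds because admissible pairs form an elementary class.
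\end{proof}

\subsection{Closed subfields}
\begin{definition}
For a subfield $A\subseteq\bK$, put $k_A=A\cap\bk$. We call $A$ \emph{closed} if $A$ is linearly disjoint from $\bk$ over $k_A$, and $A\bk\le\bK$.
\end{definition}

\begin{lemma} \label{closed}
~
\begin{enumerate}
\item \label{addconst} If $A$ is closed and $Y\subseteq\bk$, then $A(Y)$ is closed and $k_{A(Y)}=k_A(Y)$.
\item \label{gen} If $Y\subseteq\bK$ is countable and $\bk(Y)\le\bK$, then there is a countable closed $A\supseteq Y$ with $A\bk=\bk(Y)$.
\item \label{models} An elementary substructure $A$ of the pair $(\bK,\bk)$ is closed. For each Lang formula $\phi$ and tuple $b$ in $A$, it contains a tuple $s$ with $\sigma_\phi(b,s)$.
\item \label{compositum} Let $A,B,C$ be closed, with $C\subseteq A\cap B$. Suppose that $A\bk$ and $B\bk$ are linearly disjoint over $C\bk$, and that $AB\bk\le\bK$. Then $AB$ is closed and $k_{AB}=k_Ak_B$.
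\end{enumerate}
\end{lemma}
\begin{proof}
Part (\ref{addconst}) is the tower property of linear disjointness. For (\ref{gen}), take $A=k_0(Y)$, where $k_0\subseteq\bk$ is a countable field of definition for the ideal of $Y$ over $\bk$.

In (\ref{models}), linear disjointness holds because linear dependence over $\bk$ is first-order. The tuples $s$ exist in $\bK$ by Proposition~\ref{finite}, and hence in $A$. Then $A\bk\le\bK$ by Lemma~\ref{lang}.

For (\ref{compositum}), adjoin $k'=k_Ak_B$ to all three fields. This leaves $AB$ unchanged, so by (\ref{addconst}) we may assume $k_A=k_B=k_C=k'$. Choose bases $(a_r)$ of $A/C$, $(b_s)$ of $B/C$, and $(c_t)$ of $C/k'$. By the tower property, $(a_r)$ and $(b_s)$ are each independent over $C\bk$. By hypothesis, so is $(a_rb_s)$. Since $(c_t)$ is independent over $\bk$, so is $(a_rb_sc_t)$. The $k'$-span of this last family is a ring with fraction field $AB$. Hence $AB$ is linearly disjoint from $\bk$ over $k'$.
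\end{proof}

\begin{proposition} \label{types}
Every $\cL$-isomorphism $f:A\to A'$ between countable closed subfields of $\bK$ is an elementary map of the $\cL$-structure $\bK$.
\end{proposition}
\begin{proof}
We show that these isomorphisms form a back-and-forth system. Let $\tilde A\subseteq\bL$ be the compositum of the fields $\iota_j(A)$. Since $f$ preserves the relations $R_\theta$, it induces a partial elementary map $\tilde f:\tilde A\to\tilde A'$ of $\bL$, with $\tilde f\iota_j=\iota_jf$. Applying Lemma~\ref{construct}(\ref{disjoint}) in the ultrapower to a basis of $A/k_A$ shows that $\tilde A$ is linearly disjoint from $\bk$ over $k_A$.

\begin{claim} \label{const}
For each $c\in\bk$ there is $c'\in\bk$ such that $f$ extends to an $\cL$-isomorphism $A(c)\to A'(c')$ sending $c$ to $c'$.
\end{claim}
\begin{proof}
Let $q$ be the image under $\tilde f$ of the type of $c$ over $\tilde A$ in $\bL$. By Lemma~\ref{closed}(\ref{addconst}), it is enough to realize $q$ in $\bk$. If $c$ is algebraic over $k_A$, then any realization of $q$ in $\bL$ is algebraic over $k_{A'}$, and so lies in $\bk$. Otherwise $c$ is transcendental over $\tilde A$. By Fact~\ref{top}(\ref{interior}), each formula of $q$ then defines a set with non-empty interior. Now use the density of $\bk$ and saturation.
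\end{proof}

Let $B$ be a countable elementary substructure of $(\bK,\bk)$ containing $A$ and any prescribed element. By symmetry, it suffices to extend $f$ to an $\cL$-embedding of $B$ with closed image. Applying Claim~\ref{const} countably many times, we may assume $k_A=k_B$. Then $B$ is linearly disjoint from $A\bk$ over $A$. Since $A\bk\le B\bk$, Fact~\ref{basic}(\ref{base}) gives $A\le B$.

We look for a map $g:B\to\bK$ extending $f$ and satisfying the following conditions, for all tuples $b,s$ in $B$.
\begin{enumerate}
\item[(a)] If $R_\theta(b)$ holds, then so does $R_\theta(gb)$.
\item[(b)] If $b$ is linearly independent over $k_A$, then $gb$ is linearly independent over $\bk$.
\item[(c)] If $\phi$ is a Lang formula and $\sigma_\phi(b,s)$ holds, then so does $\sigma_\phi(gb,gs)$.
\end{enumerate}
Such a map will do. By (a), it is a field embedding that preserves each $R_\theta$ and its negation. By (b), $g(B)$ is linearly disjoint from $\bk$ over $k_{A'}$, so $g$ also respects the predicate for $\bk$. By (c), Lemma~\ref{closed}(\ref{models}), and Lemma~\ref{lang}, we have $g(B)\bk\le\bK$.

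By saturation, we need only satisfy finitely many of the conditions. Let $e$ be a tuple containing all the elements of $B$ that they mention. Let $V$ be the locus of $e$ over $A$, which is admissible, and put $V'=f(V)$.

The conditions of type (a) amount to a single formula $\theta$ over $\tilde A$ that holds at $\iota e$. The point $e$ is generic on $V$ over $A\bk$, and the fields $\iota_j(\bK)$ are algebraically independent over $\bk$. So $\iota e$ is generic on $\prod_j\iota_j(V)$ over $\tilde A$. By Fact~\ref{top}(\ref{interior}), there are boxes $U_j$, each containing a smooth point of $\iota_j(V)$, such that $\theta$ holds on all of $\prod_j(U_j\cap\iota_j(V)(\bL))$. The existence of such boxes is a first-order statement over $\tilde A$. So there are such boxes for $V'$ and $\tilde f(\theta)$ as well. Lemma~\ref{rich} now gives $e'\in V'(\bK)$, generic over $A'\bk$, with
\[
\bL\models\tilde f(\theta)(\iota e')\qquad\text{and}\qquad A'\bk(e')\le\bK .
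\]
Let $g:A(e)\to A'(e')$ be the field isomorphism that extends $f$ and sends $e$ to $e'$. It satisfies the chosen conditions of type (a). By genericity, $A'(e')$ is linearly disjoint from $A'\bk$ over $A'$, and hence from $\bk$ over $k_{A'}$. This gives (b).

For (c), suppose $\sigma_\phi(b,s)$ holds, with $b,s$ in $A(e)$. The tuple $gs$ is independent over $\bk$ by (b). Suppose $\phi(z';gb,c')$ holds, with $z'$ in $\bK$ and $c'$ in $\bk$. Since $A'\bk(e')\le\bK$, the tuple $z'$ lies in $A'(e',d')$ for some tuple $d'$ in $\bk$ containing $c'$. Claim~\ref{const}, applied to $f^{-1}$, gives a tuple $d$ in $\bk$ and an isomorphism $k_A(d)\to k_{A'}(d')$ that agrees with $f$ on $k_A$. By linear disjointness, it combines with $g$ to give a field isomorphism
\[
\hat g:A(e,d)\to A'(e',d').
\]
Put $z=\hat g^{-1}(z')$ and $c=\hat g^{-1}(c')$. Then $c$ lies in $\bk$, and $\phi(z;b,c)$ holds because $\phi$ is quantifier-free. So each tuple $(s,z_ls)$ is linearly dependent over $\bk$. It is then dependent over $k_A(d)$, because $A(e,d)$ is linearly disjoint from $\bk$ over $k_A(d)$. Applying $\hat g$, we see that $(gs,z'_l\,gs)$ is dependent over $\bk$. This proves $\sigma_\phi(gb,gs)$.
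\end{proof}

\subsection{Transferring NIP}
\begin{theorem} \label{nip}
Assume GL. If $L$ is NIP, then the $\cL$-structure $K$ is NIP.
\end{theorem}
\begin{proof}
Suppose an $\cL$-formula $\psi$ has the independence property. By Ramsey's theorem and saturation, there are tuples $(a_i)_{i<\omega_1}$ and $b$ in $\bK$ such that $\psi(a_i,b)$ holds exactly for even $i$, and the sequence $(a_i)$ is indiscernible in the full many-sorted ultrapower. For $I\subseteq\omega_1$, let $H_I$ be the Skolem hull of $\{a_i:i\in I\}$ in the pair $(\bK,\bk)$. Each $H_I$ is closed, by Lemma~\ref{closed}(\ref{models}).

Put $F=H_{\omega_1}\bk$, so that $F\le\bK$. By Corollary~\ref{hull}, there is a countable set $Y$ containing the coordinates of $b$ with $F(Y)\le\bK$. The ideal of $Y$ over $F$ is countably generated. So it is defined over $C\bk$, where $C=H_\alpha$ for some $\alpha<\omega_1$. Thus $C\bk(Y)$ and $F$ are linearly disjoint over $C\bk$.

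Let $E$ be any field with $C\bk\subseteq E\le F$. Then $E(Y)$ and $F$ are linearly disjoint over $E$, so Fact~\ref{basic}(\ref{base}) gives
\begin{equation} \label{eq:local}
E(Y)\le F(Y)\le\bK .
\end{equation}
Take first $E=C\bk$. Lemma~\ref{closed}(\ref{gen}) gives a countable closed $B\supseteq C\cup Y$ with $B\bk=C\bk(Y)$. Next, for $i\ge\alpha$, put $A_i=H_{\alpha\cup\{i\}}$ and take $E=A_i\bk$. Then (\ref{eq:local}) says that $A_iB\bk\le\bK$. The fields $A_i\bk\subseteq F$ and $B\bk$ are linearly disjoint over $C\bk$. By Lemma~\ref{closed}(\ref{compositum}),
\begin{equation} \label{eq:comp}
A_iB\text{ is closed, and }k_{A_iB}=k_{A_i}k_B .
\end{equation}

Enumerate the countable fields $A_i$ by the same Skolem terms in $a_{<\alpha}$ and $a_i$. The resulting sequence of infinite tuples $(A_i)_{\alpha\le i<\omega_1}$ is indiscernible in the full structure. In particular, $(\iota A_i)$ is indiscernible in $\bL$. Because $\bL$ is NIP, the truth value of each formula $\theta(\iota A_i,\iota B)$ is eventually constant. There are only countably many such formulas, so for some $i<\omega_1$ they all take the same value at $i$ and $i+1$.

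The map that fixes $B$ and sends $A_i$ to $A_{i+1}$ therefore extends to a field isomorphism $A_iB\to A_{i+1}B$ preserving every $R_\theta$. It sends $k_{A_i}$ onto $k_{A_{i+1}}$, by indiscernibility. By (\ref{eq:comp}), it is an $\cL$-isomorphism of countable closed fields, and by Proposition~\ref{types} it is elementary. But it sends $a_ib$ to $a_{i+1}b$, and these tuples disagree on $\psi$.
\end{proof}

\subsection{Failure of henselianity} \label{sec:failure}
A field is \emph{large} if every curve over it with a smooth rational point has infinitely many rational points. Real closed fields are large, and so are fields with a non-trivial henselian valuation \cite{Pop}.

\begin{lemma} \label{notlarge}
In Lemma~\ref{construct}, the set $\iota(K)$ is dense in $L^n$, and the field $K$ is not large.
\end{lemma}
\begin{proof}
Lemma~\ref{construct}(\ref{points}) with $V=\Aa^1$ gives density, and also gives some $t\in K\setminus k$. The curve
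\[
y_1^2=x^5+1,\qquad y_2^2=(tx)^5+1
\]
has the smooth point $(0,1,1)$. If $(x,y_1,y_2)$ is any $K$-point, then $(x,y_1)$ and $(tx,y_2)$ are of general type over $k$. Since $k\le K$, both $x$ and $tx$ lie in $k$, which forces $x=0$. So the curve has only four $K$-points.
\end{proof}

\begin{theorem} \label{valued}
Assume GL. Let $(L,v)$ be an NIP henselian non-trivially valued field of characteristic $0$, and let $n\ge1$. There is a countable field $K$ with pairwise independent non-trivial valuations $v_1,\ldots,v_n$ such that:
\begin{enumerate}
\item $(K,v_1,\ldots,v_n)$ is NIP.
\item No non-trivial valuation on $K$ is henselian.
\item The henselization of each $(K,v_j)$ is elementarily equivalent to $(L,v)$.
\end{enumerate}
In particular, the henselianity conjecture fails in characteristic $(0,0)$, and in characteristic $(0,p)$ for every prime $p$.
\end{theorem}
\begin{proof}
Take a countable elementary substructure of $(L,v)$ and form its completion. The completion is henselian, and it is uncountable by the Baire category theorem. It is elementarily equivalent to $(L,v)$ by Fact~\ref{top}(\ref{dense}). So we may assume that $L$ is uncountable with a countable dense subfield.

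Take $K$ from Lemma~\ref{construct}, and put $v_j=v\circ\iota_j$. The valuation rings are $\cL$-definable, so (1) follows from Theorem~\ref{nip}. Lemma~\ref{notlarge} gives (2), and shows that the $v_j$ are non-trivial and pairwise independent. The henselization of $\iota_j(K)$ inside $L$ is dense, so (3) follows from Fact~\ref{top}(\ref{dense}). For the last sentence, use the NIP valued fields $\Qq^{\alg}((t))$ and $\Qq_p$ \cite[Appendix~A]{Simon}.
\end{proof}

\begin{corollary} \label{rings}
Assume GL. Let $n\ge1$, and let $\mathcal{O}$ be $\Zz_p$ or $\Qq^{\alg}[[t]]$. There is an NIP principal ideal domain with exactly $n$ maximal ideals, whose localization at each of them is a non-henselian NIP discrete valuation ring with completion $\mathcal{O}$.
\end{corollary}
\begin{proof}
The field $L=\Frac(\mathcal{O})$ is already uncountable with a countable dense subfield, so the preceding construction applies to $L$ itself. Each $\iota_j(K)$ is dense in $L$, so the valuation ring $\mathcal{O}_j$ of $v_j$ is discrete with completion $\mathcal{O}$. By the approximation theorem, $\mathcal{O}_1\cap\cdots\cap\mathcal{O}_n$ is a principal ideal domain with $n$ maximal ideals and localizations $\mathcal{O}_j$. All of these rings are definable in the NIP structure $(K,v_1,\ldots,v_n)$.
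\end{proof}

\begin{corollary} \label{ordered}
Assume GL. There is a subfield $K\subseteq\Rr$ which, as a pure field, is NIP, unstable, and not large. In particular, it is not real closed and has no non-trivial henselian valuation.
\end{corollary}
\begin{proof}
Take $L=\Rr$ and $n=1$, and apply Theorem~\ref{nip} and Lemma~\ref{notlarge}. If $c\in K$ is positive, the conic $x^2+y^2=c$ is admissible and has a smooth real point. It therefore has a $K$-point, by Lemma~\ref{construct}(\ref{points}). So the order is definable in the pure field, which is thus unstable.
\end{proof}

Under GL, Theorem~\ref{positive} and Corollary~\ref{rings} show that the generalized henselianity conjecture holds for the rings of characteristic $m$ if and only if $m>0$. Our counterexamples have infinite dp-rank, by \cite[Theorem~1.3]{Noeth}. We do not know whether there is a strongly dependent counterexample, or whether one can be constructed without appealing to GL.

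\end{document}
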